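# Densest packings of regular heptagons and of all large regular polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no packing of congruent regular heptagons is denser than the double lattice of Kuperberg and Kuperberg, which has density 0.89269…. We also prove that a double lattice is a densest packing of the regular $n$-gon for every sufficiently large odd $n$. It follows that the heptagon packs worse than every centrally symmetric convex disc and is a local minimum of packing density. The proofs use no computer search.

## 1. Introduction

For a convex disc $K$ of area $|K|$, let $\delta(K)$ be the largest density of a packing by congruent copies of $K$. Let $\delta^*(K)\le\delta(K)$ be the largest density of a double-lattice packing. Write $\Pi_n$ for the regular $n$-gon.

**Previous results.** L. Fejes Tóth [1] proved that a lattice is optimal for every centrally symmetric disc, which settles even $n$. G. and W. Kuperberg [2] proved
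$$\delta^*(K)=\frac{|K|}{2\Delta(K)}.\tag{1}$$
Here $\Delta(K)$ is the least area of a *half-length parallelogram*: an inscribed parallelogram with two sides half as long as the longest chord parallel to them.

Kallus and Kusner [3] proved that the best double lattices of $\Pi_5$ and $\Pi_7$, and of polygons outside certain exceptional cases, are locally optimal among all packings. Hales and Kusner [4] proved $\delta(\Pi_5)=\delta^*(\Pi_5)$ with about 60 hours of computation. For odd $n\ge7$ there is numerical evidence [5], but to my knowledge no value of $\delta(\Pi_n)$ was known. The heptagon matters most, since it is conjectured to be the worst-packing convex disc [3, 6].

**Theorem 1.** With $c=\cos(\pi/7)$,
$$\delta(\Pi_7)=\delta^*(\Pi_7)=\tfrac2{97}(-111+492c-356c^2)=0.89269\ldots$$

**Theorem 2.** There is an $n_0$ such that $\delta(\Pi_n)=\delta^*(\Pi_n)$ for every odd $n\ge n_0$.

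Thus the packing problem is solved for all but finitely many regular polygons. I do not compute $n_0$, and the odd $n$ with $9\le n<n_0$ remain open.

**Corollary 3.** (a) $\delta(\Pi_7)<\delta(K)$ for every centrally symmetric convex disc $K$. (b) $\Pi_7$ is a local minimum of $\delta$ in the Hausdorff metric.

*Proof.* (a) The recently proved Reinhardt conjecture (Xue [7, Theorem 1.1], who also reports independent proofs by Vu-Le and Schmutz) gives $\delta(K)\ge0.9024$. (b) Kallus [6, Theorem 2] proved $\delta^*(K)\ge\delta^*(\Pi_7)$ for all $K$ near $\Pi_7$. ∎

As in [4], we bound the average area of Delaunay triangles. As in [3, 4], we add correction terms that cancel in the sum. The new ingredients are explicit corrections that give a sharp inequality for each single triangle, and a truncation that disposes of obtuse triangles. Every decimal below comes from an explicit elementary expression and can be checked on a pocket calculator.

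## 2. Preliminaries

Let $n$ be odd and $\alpha=\pi/n$. Let $r$ and $\rho$ be the inradius and circumradius of $\Pi_n$. Write $\|x\|$ for the distance from $x$ to $2\mathbb Z$, and put $x_+=\max(x,0)$ and $\bar x=1-x$.

It suffices to treat periodic packings. Take a periodic Delaunay triangulation of the centres, and make all later choices periodically. There are two triangles per polygon, so the density is $|\Pi_n|$ divided by twice the mean triangle area.

Fix $L$ with $2r<L<2\sqrt2\,r$. For a triangle $T$ with sides $d_e$, let $\tilde T$ be the acute triangle with sides $\tilde d_e=\min(d_e,L)$.

**Lemma 4.** Over one period, $\sum|T|\ge\sum|\tilde T|$.

*Proof.* We have $|T|=\frac14\sum d_e^2\cot\gamma_e$, where $\gamma_e$ is the angle opposite $e$. The two angles opposite a Delaunay edge sum to at most $\pi$, so their cotangents have nonnegative sum. Replacing every $d_e$ by $\tilde d_e$ therefore does not increase the total. Finally, $\frac14\sum\tilde d_e^2\cot\gamma_e\ge|\tilde T|$ is the Neuberg–Pedoe inequality [8]. ∎

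Consider two polygons with centres $O,O'$ at distance $d$. Let $p\alpha$ be the oriented angle from a side normal of the first to $O'-O$. Let $q\alpha$ be the oriented angle from a side normal of the second to $O-O'$. Then $p,q\in\mathbb R/2\mathbb Z$. Define the *misalignment* $m$ and two further quantities by
$$m=\|p-q\|,\qquad t=\alpha\min(\|p\|,\|q\|),\qquad w(m)=r+\rho\cos(\bar m\alpha).$$
So $m=0$ for point reflections and $m=1$ for translates.

Centre both polygons at the origin and add the first to the negative of the second. Every side of this Minkowski sum is at distance $w(m)$ from the origin. Hence the original polygons have disjoint interiors exactly when
$$d\cos t\ge w(m).\tag2$$
The triangle inequality gives
$$\min(\|p\|,\|q\|)\le1-\tfrac m2,\qquad\max(\|p\|,\|q\|)\ge\tfrac m2.\tag3$$
Around a triangle, the differences $p-q$ sum to $3n\equiv1\pmod 2$. Therefore
$$m_1+m_2+m_3\ge1.\tag4$$

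## 3. The heptagon: geometric reduction

Let $n=7$, with unit sides and $L=2.42$. Write $s_x=\sin x\alpha$. Then
$$s_1\approx.433884,\quad s_2\approx.781831,\quad s_3\approx.974928,\quad r\approx1.038261,\quad\rho\approx1.152382.$$
Put $\mu=s_2-s_3/2\approx.294368$ and $a=1/(2\mu)\approx1.698557$. Define
$$R(x)=\frac{s_x}{s_{2+x}},\quad P(x)=\frac{s_2}{s_{2+x}},\quad C(x)=as_2R(x),\quad\kappa(x)=\frac\mu2\cot\big((2+x)\alpha\big),$$
$$C_1=C(1)\approx.591009,\qquad G=\kappa(0)+\kappa(1)=\tfrac12\big(P(1)-\tfrac12\big)\approx.150969,$$
$$H=C_1+G\approx.741978,\qquad\mathcal A=\tfrac12|\Pi_7|+\mu H\approx2.035370.$$

### 3.1 The correction

Call an edge *short* if $d\le L$. For each short edge choose a side normal $\mathbf n$ that realizes the angle $t$. Following [4], call its polygon the *receptor* and the other polygon the *pointer*.

No side normal of the pointer lies strictly between $-\mathbf n$ and the direction to the receptor's centre. Choose a vertex $X$ of the pointer whose normal cone contains both directions. Let $\ell_e$ be the line through $X$ perpendicular to $\mathbf n$. Its distances from the two centres are
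$$h_{\rm ptr}=\rho\cos(\bar m\alpha),\qquad h_{\rm rec}=r+\zeta,$$
where the *slack* $\zeta=d\cos t-w(m)$ lies in $[0,.344]$.

Let $T$ be a triangle containing the edge, and let $\mathbf u$ be the unit vector along $\ell_e$ pointing to the side of $T$. The *inner side* of the receptor is the side with normal $\mathbf n$. The inner side of the pointer is the side leaving $X$ towards $T$. It makes an angle $x\alpha$ with $\mathbf u$, where $0\le x\le2$ and $m=\|x\|$. Put
$$y=\langle O_{\rm rec}-X,\mathbf u\rangle,\qquad z=\langle O_{\rm ptr}-O_{\rm rec},\mathbf u\rangle,$$
$$\omega=\tfrac12z(h_{\rm ptr}-h_{\rm rec})+\tfrac{\rho^2}4\big(s_{2(x-1)}-(x-1)s_2\big).$$
Let $[y]$ denote the point of the interval from $-.16$ to $.16$ nearest to $y$. Define
$$\chi(T,e)=\mu m\,[\,y+\bar x/10\,]-\omega,$$
and put $\chi=0$ on edges that are not short. Passing to the other triangle on $e$ reverses the signs of $y$, $z$ and $\bar x$. So the corrections cancel in pairs.

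**Proposition 5.** Every triangle satisfies $|\tilde T|+\sum_e\chi(T,e)\ge\mathcal A$.

With Lemma 4 this gives $\delta(\Pi_7)\le|\Pi_7|/(2\mathcal A)$. We show in §3.3 that the double lattice attains this value. So Theorem 1 follows from Proposition 5.

### 3.2 Triangles with a long edge

We claim that $|\chi|\le.66(d-2r)$ on every short edge. Put
$$g_0=w(m)-2r=2\rho\,s_{m/2}\,s_{1-m/2},\qquad g=g_0+\zeta\le.344.$$
Then $.1112\,m(2-m)\le g_0\le.1142$ and $d\ge2r+g+z^2/4.84$. Hence
$$.66(d-2r)-\tfrac12|z|g\ge.66g-.46g^2\ge.607g_0\ge.067\,m(2-m).$$
The inequality $0\le\sin k\theta-k\sin\theta\le\theta^3(k-k^3)/6$, with $k=\bar m$ and $\theta=2\alpha$, gives
$$|\chi|\le\tfrac12|z|g+.048m+.081m\bar m.$$
The claim follows.

Now let one side of $\tilde T$ equal $L$. The area is concave in each of the other two sides separately, on the range from $2r$ to $L$. Checking the four endpoint pairs gives
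$$|\tilde T|\ge2.0419+.66(\tilde d_1-2r)+.66(\tilde d_2-2r).$$
This proves Proposition 5 for such triangles. From now on all three edges are short.

### 3.3 An area identity

Consider a corner of $T$ with angle $\gamma$. Let its two edges have misalignments $m,m'$, and let the opposite edge have misalignment $m''$. By concavity, $w(m'')\ge2r+(\rho-r)m''$, so
$$\gamma\ge2\arcsin\big(w(m'')/4.84\big)\ge.8868+.0522m''.$$
By (4),
$$\gamma/\alpha\ge2.092-.117(m+m').\tag5$$

Let $\beta=b\alpha=\gamma\pm t\pm t'$ be the angle between the normals from this centre to its two lines $\ell_e$. The three angles $\beta$ sum to $\pi$. By (3) and (5),
$$b\ge.092+.383(m+m')>0.\tag6$$

Let the normals of the polygon's two inner sides differ by the signed angle $2j\alpha$. Let $k$ be the number of edges of $T$ for which it is the pointer. By (3), an inner normal is turned from its edge towards $T$ by at most $(1-m/2)\alpha$ for a receptor, and by at most $(2-m/2)\alpha$ for a pointer. So (5) gives $2j+k>0$. Thus $j\ge0$, and $j\ge1$ for a double receptor. Moreover
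$$b=2j+x+x',$$
where the parameter of an edge is counted as $0$ at its receptor.

Move the two lines inwards until they support this polygon. Together with the chain of $j+1$ sides from one inner side to the other, they bound a region. Call its area $\mu C_i$, where $i$ denotes the corner.

Measure the distance from the intersection of these two lines to $X$ for a pointer, and call it $P_e$. For a receptor, measure the distance to the nearer end of the inner side, and call it $R_e$. The law of sines, and differentiation of the area, give
$$P_e=\frac{s_{j+1}s_{j+x'}}{s_1s_b},\qquad\frac{\partial C_i}{\partial x}=a\alpha P_e^2.\tag7$$
In particular:

| Corner | $C_i$ | Distances |
|---|---|---|
| pointer once, $j=0$ | $0$ | $P_e=R_{e'}=0$ |
| pointer once, $j=1$ | $C(x)$ | $P_e=P(x)$, $R_{e'}=R(x)$ |
| double receptor, $j=1$ | $0$ | $R_e=R_{e'}=0$ |
| double pointer, $j=0$ | $as_xs_{x'}/s_{x+x'}\ge.38\min(x,x')$ | $P_e=s_{x'}/s_{x+x'}$ |
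| double pointer, $j=1$ | $\ge C(x)+C(x')$ | $P_e\ge P(x)$ |
| $j\ge2$ | $\ge C(2)+.16(x+x')$ | $P_e\ge1$ |

The area bounds in the last two rows follow by integrating (7).

Return to the unmoved lines, and let $Q_i$ be their intersection at corner $i$. The triangle $Q_1Q_2Q_3$ has angles $\beta_i$, or is a point. For an edge $e$ from corner $i$ to corner $i'$ in anticlockwise order, put
$$K_e=\tfrac\mu2(\cot\beta_i+\cot\beta_{i'})>0.$$
There is a real number $\tau$ such that $Q_{i'}-Q_i=2\tau\sqrt{K_e}\,\mathbf u_e$ for all three edges. The triangle $Q_1Q_2Q_3$ has signed area $\mu\tau^2$.

The *kite* at $i$ has as vertices $O_i$, $Q_i$ and the feet of the perpendiculars from $O_i$ to its two lines. As a sum of signed areas, $T$ consists of the three kites, the triangle $Q_1Q_2Q_3$, and a term $\frac12z(h_{\rm ptr}-h_{\rm rec})$ for each edge.

Without slack, a kite consists of:

- the region of area $\mu C_i$;
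- $2j+k$ fourteenths of the heptagon, each of area $\rho^2s_2/4$;
- a triangle of signed area $\rho^2s_{2(x-1)}/4$ for each pointer role.

Let $\mu I_i$ be the increase in its area caused by slack. Since $\sum_i(2j+k)=7-\sum_e(x_e-1)$, we obtain
$$|T|=\tfrac12|\Pi_7|+\mu\Big(\sum_i(C_i+I_i)+\tau^2\Big)+\sum_e\omega_e.$$
Proposition 5 therefore amounts to
$$\sum_i(C_i+I_i)+\tau^2+\sum_em_e[\,y_e+\bar x_e/10\,]\ge H.\tag8$$

Put $\epsilon_e=1$ if $e$ runs anticlockwise from pointer to receptor, and $\epsilon_e=-1$ otherwise. Without slack, measuring along $\ell_e$ gives
$$y_e+\bar x_e/10=Y_e+2\epsilon_e\tau\sqrt{K_e},\qquad Y_e:=P_e-R_e-\tfrac12+\bar x_e/10.\tag9$$

In the Kuperberg packing, each hole lies between two translates touching vertex to mid-side and a third heptagon flush with both. It is described by three single pointers with $j=1$ and $x=(1,0,0)$, and with $y=0$ on the first edge. Then (9) gives $\tau^2=G$. So each hole has area $\mu H$, and the density is $|\Pi_7|/(2\mathcal A)$.

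### 3.4 Removing the slack

A kite with heights $h,h'$ has area $\big(2hh'-(h^2+h'^2)\cos\beta\big)/(2\sin\beta)$. Its side on the first line has signed length $(h'-h\cos\beta)/\sin\beta$, which is at least $\frac12$ for a receptor when there is no slack. So slack $\zeta$ on an edge $e$ with receptor $i$ has three effects:

- It contributes at least $a\zeta(1-\zeta\cot\beta_i)$ to $I_i$.
- It adds $\zeta\cot\beta_i$ to $y_e$ in (9).
- It adds $\pm\zeta/\sin\beta_i$ to $y_{e'}$, where $e'$ is the other edge at $i$. The sign is $+$ if $i$ is the pointer of $e'$.

The contribution to $I_i$ is nonnegative if $b\ge1$. Call a corner *thin* if it is a receptor and $b<1$. Such a corner is a single pointer with $j=0$ and $m=x=b$, so (6) gives $b\ge.149$. On its receptor edge, (3) and (5) give
$$t'/\alpha\ge1.092-.617b-.117m'.$$
The tangent to the cosine at $1.092\alpha$ then gives $\zeta\le2.42\cos t'-w(m')\le.059+.316b$. Using $\cot\beta\le1/\beta$, we get
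$$-I_i\le1.7(.059+.316b)(.132/b-.295)_+\le(.131-.158b)_+\le.16\,\bar b.\tag{10}$$

**A corner with $j\ge2$.** Bound each edge term in (8) below by $-.16m_e$ and charge it to the pointer. By the table and (10), every corner then contributes at least $-.16$. A corner with $j\ge2$ contributes at least $C(2)>1.0649$. As $1.0649-.32>H$, inequality (8) holds.

**All corners have $j\le1$.** At a single pointer, $b\le4$. Slack can then lower an edge term only if $\cot\beta<0$. The loss is at most $.23\zeta$, while $I_i\ge a\zeta$.

At a double receptor, $b=2$. Each slack costs at most $\min(1.28\zeta,.32)$, and this is at most $a\zeta(1-.8\zeta)$ for $\zeta\le.344$.

So apart from (10), slack pays for itself. It remains to prove the following.

**Proposition 6.** Suppose that all $j\le1$. For every real $\tau$,
$$\Phi:=\sum_iC_i+\tau^2+\sum_em_e\big[\,Y_e+2\epsilon_e\tau\sqrt{K_e}\,\big]\ge H.$$
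If there is a thin corner, then $\Phi\ge H+.16\,\bar b$.

There is at most one thin corner, because the three values of $b$ sum to $7$.

## 4. Proof of Proposition 6

### 4.1 Tools

Put $E_e=Y_e-K_e-G$.

**Lemma 7.** Choose weights $0\le\nu_e\le m_e$ with $\sum\nu_e\le1$. For a set $S$ of edges, put $N_S=1-\sum_{e\in S}\nu_e$ and
$$M_S=\sum_{e\in S}\nu_e(E_e+N_SK_e)+4\sum_{\{e,f\}\subseteq S,\ \epsilon_e\ne\epsilon_f}\nu_e\nu_f\sqrt{K_eK_f}.$$
Then
$$\Phi-H\ge\sum_iC_i-C(1)-.16\sum_e(m_e-\nu_e)-G\Big(1-\sum_e\nu_e\Big)+\min_SM_S.$$

*Proof.* Use $m[y]\ge\nu\min(y,G)-.16(m-\nu)$, and let $S$ be the set of edges where the minimum is $y$. Put $\lambda=\sum_S\epsilon_e\nu_e\sqrt{K_e}$. Then $\tau^2+2\tau\lambda\ge-\lambda^2$, and
$$\lambda^2=(1-N_S)\sum_S\nu_eK_e-\sum_{\{e,f\}\subseteq S}\nu_e\nu_f\big(\epsilon_e\sqrt{K_e}-\epsilon_f\sqrt{K_f}\big)^2.\qquad∎$$

Weights that are not specified below are zero. Corners now carry letters, and $C_1$ always means $C(1)$. Define
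$$U(x)=P(x)-\kappa(x)-P(1)+\kappa(1)+\bar x/10,\qquad V(\xi)=R(\xi_+)+\kappa(\xi)-\kappa(0).$$
Suppose an edge has parameter $x$, its pointer is a single pointer with $j=1$, and its receptor has $b=2+\xi$. Then $E_e=U(x)-V(\xi)$.

For $x,u,v$ between $0$ and $1$ we have:

- **(F1)** $R(x)\le x(.4451+.129\bar x)$ and $C(x)\ge C_1x+.1x\bar x$. If $x_1+x_2+x_3=1$ with $x_i\ge0$, then $\sum C(x_i)\ge C_1+.2598\sum_{i<k}x_ix_k$.
- **(F2)** $C(1+v)\ge C_1+.465v$.
- **(F3)** $.141\le G-.039x\bar x\le\kappa(x)+\kappa(\bar x)\le G$. Also $0<-\kappa'(x)\le.109$ and $0<-\kappa'(1+v)\le.07$.
- **(F4)** $.361x\le V(x)\le x(.466-.104x)$ and $0\le V(-u)\le.189u$.
- **(F5)** $U(x)\ge.1126\bar x+.076\bar x^2$ and $U(1+v)\ge-.113v$.

To verify these, write $R(x)=R(1)x+x\bar x\psi(x)$. Since $R(x)=\cos2\alpha-s_2\tan((\frac32-x)\alpha)$, we have $R''<0$, $R'''>0$ and $R''''<0$ for $0\le x\le1$. So $\psi$, the negative of a second divided difference, is decreasing and convex. The values needed are
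$$R(1)\approx.445042,\quad\psi(0)\approx.128993,\quad\psi(\tfrac12)\approx.097835,\quad\psi(1)\approx.07588.$$
Also $C=as_2R\approx1.327985R$ and $\kappa(0)-\kappa=\mu R/(2s_2)\approx.188255R$.

These facts give (F1), (F3) and the first part of (F4). For the three-term inequality, apply Jensen's inequality to $\psi$ with weights $x_i\bar x_i$; the weighted mean of the $x_i$ is at most $\frac12$. The second part of (F4) follows from convexity of the cotangent, and (F2) from $C'\ge a\alpha s_2^2$.

For (F5), we have $U(1)=0$ and $U'(1)\approx-.11265$. With $c=\cot((2+x)\alpha)$ and $0\le x\le2$,
$$U''(x)\ge\alpha^2\big(s_2(1+2c^2)-.377|c|\big)\ge.152.$$

Direct each edge from pointer to receptor. Either the edges form a cycle, or there is one double pointer and one double receptor.

### 4.2 The cyclic case

Name each edge after its pointer, and write $b=2+\xi$ at each corner. Then $\sum\xi=1$. We have $\xi=x$ if $j=1$, and $\xi=x-2$ if $j=0$.

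**(a) All corners have $j=1$.** Take $\nu_e=x_e$. If $f$ follows $e$ in the cycle, then $E_e\ge.1126\bar x_e-.466x_f$ and $K_e\ge.141$.

Expand the resulting bound for $M_S$ in the products $x_ex_f$. The coefficient of $x_ex_f$ is nonnegative if $e\notin S$. If $e\in S$, it is at least $.1126-.466+\min(.1126,.141)>-.241$. By (F1), $\Phi\ge H$.

**(b) An edge $e$, whose pointer has $\xi=1+v$, points to a corner with $\xi=-u$, where $0\le u,v\le1$.** This includes every configuration in which two corners have $j=0$.

Take $\nu_e=\bar v$ and put $h=(u-v)_+$. By (F3)–(F5),
$$E_e+vK_e\ge-.113v+v(G-.07v)-.189\bar v(v+h)\ge-.152v-.189h.\tag{11}$$
The third corner has $\xi=u-v$. The other two corners and their edges therefore contribute at least $C(h)-.16(v+2h)$. Hence
$$\Phi-H\ge(.465-G-.16-.152)v+(.591-.32-.189)h\ge0.$$

In the remaining cases the cycle is $A\to B\to Z\to A$, and only $Z$ has $j=0$. Put $\xi_Z=-u$, so that $x_A+x_B=1+u$.

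**(c) $u\ge1$.** This is the only case with a possible thin corner, and $b_Z=2-u$. For $0\le x\le2$, (F1) and (F2) give
$$C(x)-.16\|x\|\ge.431+.625(x-1)+.194(1-x)_+.$$
With all weights zero, Lemma 7 gives
$$\Phi-.16\,\bar b_Z\ge.702+.625(u-1)+.194\big((1-x_A)_++(1-x_B)_+\big).$$
This exceeds $H$ if $u\ge1.1$ or $\min(x_A,x_B)\le.75$.

Otherwise $.75\le x_B\le1.35$, $Y_B\ge.246$ and $K_B\le\kappa(0)+\kappa(-1.1)\le.463$. Take $\nu_B=.2$. Then every $M_S\ge0$, and the bound improves by $.2(.16+G)>.06$. This suffices.

**(d) $u\le1$ and $x:=x_B\le1$.** The case $x_B\ge1$ is covered by (b). Take $\nu_B=x$ and $\nu_A=\min(\bar x,\bar u)$. We have
$$E_B\ge.1126\nu_A-.189u,\qquad K_A\ge.1126\bar u,\qquad E_A\ge U_0-x(.466-.104x),$$
where $U_0=.1126(x-u)$ if $u\le x$, and $U_0=-.113(u-x)$ otherwise. Checking the four subsets of $\{A,B\}$ gives
$$M_S\ge M:=-.189ux+\nu_A\big(U_0+.1126\bar ux-x(.466-.104x)\big),$$
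since the expression in parentheses is nonpositive.

If $u\le x$, Lemma 7 gives
$$\Phi-H\ge C(\bar x+u)+C(x)-C_1-.32u+M.$$
The right side is concave in $u$. It is at least $.019x\bar x$ at $u=0$, and at least $x(.082x+.009\bar x)$ at $u=x$. So it is nonnegative.

If $u=x+v$ with $v\ge0$, Lemma 7 gives
$$\Phi-H\ge.465v+C(x)-.16(x+u)-Gv+M.$$
Use $\bar x\ge\bar u$ and $.104x+.1126\bar u\ge.104\bar v$. The right side is then at least
$$v(.041-.104x\bar u)+x(.082u+.009\bar u),$$
which is nonnegative because $x\bar u\le\frac14$.

### 4.3 The non-cyclic case

Let the edges be $1:A\to Z$, $2:A\to B$ and $3:B\to Z$. Then $b_Z=2$. Replacing $\tau$ by $-\tau$ if necessary, assume $\epsilon_1=-1$ and $\epsilon_2=\epsilon_3=1$. Write $b_B=2+\xi_B$.

**Suppose $j_A=1$.** Then $x_1+x_2+\xi_B=1$. Compare with the cyclic data $\xi=(x_1,x_2,\xi_B)$.

By the table, $\sum C_i$ is at least its cyclic value. The same holds for each $Y_e-\theta K_e$ with $0\le\theta\le1$, because for $i=1,2$,
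$$P_i\ge P(x_i),\qquad\kappa(x_1+x_2)\le\kappa(x_i),\qquad\theta\kappa(0)\le R(x_i)+\theta\kappa(x_i).$$
So every bound obtained from Lemma 7 in §4.2 holds here too.

**Suppose $j_A=0$.** Then $\xi_B=3-x_1-x_2\ge-1$, so no corner is thin. Put $s=s_{x_1+x_2}$. Direct calculation gives
$$4\sqrt{K_1K_2}=\frac{2\mu}s\ge\frac{.5887}s,\qquad\sqrt{K_1/K_2}=\frac{\sin\beta_B}{s_2}.$$
If $x_1+x_2\ge2$, the product formula for sines gives
$$C_A=C(x_1+x_2-2)+a\,s_{2-x_1}s_{2-x_2}/s.\tag{12}$$
Log-concavity of $(\sin\theta)/\theta$ gives
$$a\,s_\nu s_{\nu'}\ge a\alpha s_1\nu\nu'\ge.3307\nu\nu'\qquad(\nu,\nu'\ge0,\ \nu+\nu'\le1).\tag{13}$$

**(e) $\xi_B=1+v\ge1$.** Here $m_1+m_2\le v+2\min(x_1,x_2)$. By the table, $C_A-.16(m_1+m_2)\ge-.16v$. The calculation in (b), with $u=0$, applies to edge 3.

**(f) $j_B=0$ and $\xi_B=-v$.** Now $m_1+m_2=\bar v$, $m_3=v$ and $s\ge s_3$. Take $\nu_1=m_1$ and $\nu_2=m_2$. By (12) and (13),
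$$C_A\ge C(1+v)+.3307m_1m_2/s.$$
Use $s_{2-m}\ge s_2-.348m$ and the calculation in (11). For $\{e,f\}=\{1,2\}$ they give
$$E_e+vK_e\ge-.152v-(.1+.348/s)m_f.$$
Collect the coefficient of $m_1m_2$ in the bound for $C_A+M_S$.

- If neither edge is in $S$, it is positive.
- If both are in $S$, it is at least $.2234/s-.2>0$.
- If exactly one is in $S$, then $K_e\ge G-.07v$ shows that it is at least $.033-.07v\ge-.04v^2$.

Hence
$$\Phi-H\ge(.465-.16-G)v-.152v\bar v-.01v^2\ge0.$$

**(g) $j_B=1$ and $x:=\xi_B\le1$.** Here $x_1+x_2=2+\bar x$. Put
$$u=\min(m_1,m_2,x),\qquad\nu=(m_1-u,\ m_2-u,\ x).$$
There are two possibilities.

- Both $x_1,x_2\ge1$, and $u=x$.
- $\{x_1,x_2\}=\{1-h,\,2-u\}$ with $h=x-u\ge0$, and $\nu_1\nu_2=0$.

In both, $\nu_1+\nu_2=\bar x$. Also $x_f=2-u-\nu_f$ whenever $\nu_e>0$ and $\{e,f\}=\{1,2\}$.

*Step 1: the discarded weight.* We improve the term $-.32u$ in Lemma 7 by using $[y]+[y']\ge\min(0,y+y')$. Put $\sigma=\sqrt{K_1}-\sqrt{K_2}$, so that $0\le\sigma\le.247\sqrt G\le.096$. The weight $u$ removed from edges 1 and 2 contributes at least
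$$u\min(0,Y_1+Y_2)-2u\sigma\tau_+.$$
In completing the square in Lemma 7, the last term costs at most $u^2\sigma^2\le.01ux$. If $1\in S$, it costs at most a further $2u\sigma\nu_1\sqrt{K_1}\le.1x\nu_1$. Let $M'_S$ be $M_S$ with $E_1$ lowered by $.1x$. Then
$$\Phi-H\ge C_A+u\min(0,Y_1+Y_2)+C(x)-C_1-.01ux+\min_SM'_S.\tag{14}$$

*Step 2: the corner $A$.* We claim that
$$C_A+u\min(0,Y_1+Y_2)\ge C(\bar x)+\frac{as_1s_u+.3307\nu_1\nu_2}s-.336ux.\tag{15}$$
We have $Y_1+Y_2=(s_{x_1}+s_{x_2})/s-1-R(x)-.1\bar x$. Moreover
$$\frac{s_1+s_{1+\bar x}}s=\frac1{\cos\alpha-s_1\tan(\bar x\alpha/2)}\ge1.1099+.1199\bar x.$$
By (F1), it follows that $Y_1+Y_2\ge-.336x$ when $\{x_1,x_2\}=\{1,1+\bar x\}$.

In the first possibility, concavity of the sine preserves this bound. Then (15) follows from (12), (13) and the identity $s_{x+\nu_1}s_{x+\nu_2}=s_xs_1+s_{\nu_1}s_{\nu_2}$.

In the second, $Y_1+Y_2$ falls by at most $\alpha(1-\cos2\alpha)h/s\le.169h/s$. But (12) gives
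$$C_A-C(\bar x)=as_us_{1+h}/s\ge(as_1s_u+.255uh)/s.$$
This proves (15).

*Step 3: the terms $M'_S$.* Define
$$\eta=.1126+.038\bar x,\qquad c=.1+\frac{.351+.063x}s,$$
$$\Xi=x(.2028-.142x)+u\Big(.1+\frac{.28+.079x}s\Big)\ge.38u.$$
Taylor's formula gives $s_2-s_{2-u}\le u(.28+.079x)$. If $\nu_1\nu_2>0$, then $u=x$, and concavity gives
$$s_{2-x}-s_{2-x-\nu_f}\le\nu_f\frac{s_{2-x}-s_1}{\bar x}\le\nu_f\,\alpha\cos\frac{(3-x)\alpha}2\le(.351+.063x)\nu_f.$$
Combine these with (F4) and (F5). On edges of positive weight we obtain
$$E_2+x\eta\ge-\Xi-c\nu_1,\qquad(E_1-.1x)+x\eta\ge-\Xi+.26x-c\nu_2.$$

Next, $E_3=U(x)\ge\eta(\nu_1+\nu_2)$ and $K_1\ge K_2\ge\max(\eta,.141)$. So each $e\in S\cap\{1,2\}$ receives a term $\nu_ex\eta$ in $M'_S$. It comes from $E_3$ if $3\in S$, and from $N_SK_e$ otherwise.

Now collect the coefficient of $\nu_1\nu_2$, including the term $.3307/s$ from (15).

- If both of the edges $1,2$ are in $S$, it is at least $(.2174-.126x)/s-.2$.
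- If exactly one is, it is at least $.041-(.0203+.063x)/s$.

Both quantities are at least $-.126x$. If $1\in S$, this loss is covered by $.26x\nu_1$. If $1\notin S$, it is at most $\nu_1\Xi$. Thus for every $S$,
$$M'_S+.3307\nu_1\nu_2/s\ge-\bar x\,\Xi.\tag{16}$$

*Step 4: summation.* By (14)–(16) and (F1),
$$\Phi-H\ge x\bar x(.057+.142x)+\frac{as_1s_u-u\bar x(.28+.079x)}s-u(.1\bar x+.346x).$$
We have $as_1s_u\ge u(.3307-.012x^2)$, and convexity gives $1/s\ge1.025+.105x$. So the fraction is at least $u(.0519+.211x+.089x^2)$. Since $x\ge u$,
$$\Phi-H\ge u(.0089+.05x-.053x^2)\ge0.$$

This completes the proofs of Propositions 6 and 5, and of Theorem 1. ∎

## 5. Proof of Theorem 2

Now take $\rho=1$ and $L=2.1$. Fix the residue of $n$ modulo $6$, so that $\vartheta=-n/3\in\mathbb R/2\mathbb Z$ is fixed. Implied constants are independent of $n$.

By (2), two polygons touch at distance
$$d_0(p,q)=2+\tfrac{\alpha^2}2\big(c(p,q)-1\big)+O(\alpha^4),\qquad c(p,q):=2\min(\|p\|,\|q\|)^2-\bar m^2.\tag{17}$$
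The error term also has Lipschitz constant $O(\alpha^4)$.

### 5.1 The limit problem

For an equilateral triangle traversed anticlockwise, $p_{e+1}=q_e+\vartheta$. Call such data a *model*. The models form a 3-torus with coordinates $\mathbf q=(q_1,q_2,q_3)$.

Call a triangle or model *aligned* if its misalignments are $1,0,0$ in some order. The edge with $m=1$ is its *row edge*. The aligned models form three circles in the direction $(1,1,1)$.

**Lemma 8.** There is a continuous, piecewise quadratic function $W$ on $\mathbb R/2\mathbb Z$ such that
$$\mathcal E(\mathbf q)=\sum_e\big(c(p_e,q_e)+W(p_e)-W(q_e)\big)$$
has the following properties.

1. Its minimizers are exactly the aligned models whose row edge has $\min(\|p\|,\|q\|)=t_0$. Here $t_0=\frac13$ if $3\mid n$, and $t_0=0$ otherwise.
2. There is an $\eta>0$ such that $\mathcal E(\mathbf q)\ge\mathcal E(\mathbf q')+\eta|\mathbf q-\mathbf q'|$ whenever $\mathbf q$ and $\mathbf q'$ are sufficiently near the same minimizer, $\mathbf q'$ is aligned, and they agree in one coordinate.

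*Proof.* **Suppose $3\mid n$.** Then $\vartheta=1$, and we take $W=0$. For each edge choose a real $t_e$, congruent to $p_e$ or $q_e$, with $|t_e|=\min(\|p_e\|,\|q_e\|)$. Call the corresponding end the receptor and the other end the pointer.

The difference $t_{e+1}-t_e$ is within $\sum'm$ of an odd integer, where $\sum'$ runs over the edges whose pointer is the common corner. The function $1-(1-x)_+^2$ is increasing and subadditive for $x\ge0$. Hence
$$(t_{e+1}-t_e)^2\ge1-\textstyle\sum'(2m-m^2).$$
Summing over the corners gives $3\sum t_e^2\ge\sum(t_{e+1}-t_e)^2\ge\sum\bar m_e^2$. Therefore
$$\mathcal E\ge-\tfrac13\sum\bar m_e^2=-\tfrac23+\tfrac13\Big(\sum m_e-1\Big)+\tfrac13\sum m_e\bar m_e.$$
By (4), the value $-\frac23$ can occur only for aligned models. If the row edge of an aligned model has $\min(\|p\|,\|q\|)=t$, then $\mathcal E=-\frac23+6(t-\frac13)^2$. This proves part 1.

**Suppose $3\nmid n$.** Put
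$$f(p)=\min\big(\|p\|^2-\tfrac12,\ \|p+1\|^2+\tfrac16\big).$$
Assume $\|p\|\le\|q\|$, the other case being symmetric. Choose real representatives with $|p|=\|p\|$ and $q=p\pm m$. Put $q^*=p\mp\bar m$, which is congruent to $q+1$. Then
$$c(p,q)=(p^2-\tfrac12)+\bar m(q^2-\tfrac12)+m(q^{*2}+\tfrac16)+\tfrac m3.$$
Consequently
$$c(p,q)\ge f(p)+f(q)+\tfrac m3+m\bar m\,\big|2\|q\|-\tfrac53\big|.\tag{18}$$

The multiples of $\vartheta$ are the six points of $\frac13\mathbb Z/2\mathbb Z$. Direct summation for $|p|\le\frac16$, and periodicity, give
$$F(p):=\sum_{k=0}^5f(p+k\vartheta)=6\operatorname{dist}(p,\tfrac13\mathbb Z)^2-\tfrac{11}9.$$
The function $g(q)=\frac13F(q)-f(q)-f(q+\vartheta)$ has sum zero on each orbit. So $W(q)=\frac16\sum_{k=0}^5k\,g(q+k\vartheta)$ satisfies $W(q+\vartheta)-W(q)=g(q)$. By (18) and (4),
$$\mathcal E\ge\tfrac13\sum F(q_e)+\tfrac13\sum m_e\ge-\tfrac89.$$
Equality forces all coordinates into $\frac13\mathbb Z$. Equality in (18) and (4) then forces an aligned model with $\{p,q\}=\{0,1\}$ on the row edge. These models do give equality, which proves part 1.

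**Part 2.** In both cases, near a minimizer the proof shows that $\mathcal E-\min\mathcal E$ is at least a positive multiple of $\sum m_e\bar m_e$. It is therefore at least a positive multiple of the distance to the aligned circle.

Locally, $\mathcal E$ is a quadratic polynomial on each of the wedges cut out by the planes $p_e-q_e\in\mathbb Z$, and all these planes contain the circle. On each wedge, the differential at the minimizer obeys the same lower bound by distance. The distance from $\mathbf q$ to the circle is comparable to $|\mathbf q-\mathbf q'|$. Part 2 now follows by continuity of these finitely many differentials. ∎

### 5.2 From the limit to the exact problem

For a triangle of three non-overlapping polygons, put
$$\hat A(T)=|\tilde T|+\frac{\alpha^2}{2\sqrt3}\sum_e\big(W(p_e)-W(q_e)\big).$$
The added terms cancel across each edge. By Lemma 4 and (1), it suffices to show that the mean of $\hat A$ is at least $\Delta:=\Delta(\Pi_n)$. Put
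$$A_*=\sqrt3+\frac{\alpha^2}{2\sqrt3}(\min\mathcal E-3).$$

All sides are at least $2\cos\alpha$. So for a large fixed $B$, every triangle with a side longer than $2+B\alpha^2$ has $\hat A\ge A_*+\alpha^2$.

Consider any other triangle, with sides $\mathbf d$. Its model $\mathbf q$ is obtained by keeping the orientations of the polygons and the direction of one edge of largest misalignment, and making the triangle equilateral. On each edge, the true $p_e$ and $q_e$ differ from the model values by a common shift $\sigma_e(\mathbf d)/\alpha=O(\alpha)$. Here $\sigma_e$ is smooth and vanishes at $(2,2,2)$.

Let $\zeta_e=d_e-d_0(p_e,q_e)\ge0$, using the true values. By (17),
$$\hat A(T)=\sqrt3+\frac1{\sqrt3}\sum\zeta_e+\frac{\alpha^2}{2\sqrt3}\big(\mathcal E(\mathbf q)-3\big)+\mathcal R(\mathbf q,\mathbf d),\qquad\mathcal R=O(\alpha^3).\tag{19}$$
Near a minimizer, a common shift of $p_e$ and $q_e$ does not change the quadratic piece in use. So there we also have
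$$|\mathcal R(\mathbf q,\mathbf d)-\mathcal R(\mathbf q',\mathbf d')|=O\big(\alpha^3|\mathbf q-\mathbf q'|+\alpha|\mathbf d-\mathbf d'|\big).\tag{20}$$

Every model $\mathbf q'$ is realized by a triangle $T'$ of three pairwise touching polygons. Indeed, the equations $d'_e=d_0(p_e,q_e)$ ask for a fixed point of a contraction with constant $O(\alpha)$. Comparing these equations with those for $T$ gives
$$|\mathbf d-\mathbf d'|=O\Big(\alpha^2|\mathbf q-\mathbf q'|+\sum\zeta_e\Big).$$
For $\mathbf q,\mathbf q'$ as in Lemma 8(2) and large $n$, equations (19) and (20) now give
$$\hat A(T)-\hat A(T')\ge\Big(\frac{\eta\alpha^2}{2\sqrt3}-O(\alpha^3)\Big)|\mathbf q-\mathbf q'|+\Big(\frac1{\sqrt3}-O(\alpha)\Big)\sum\zeta_e\ge0.\tag{21}$$

Next take two aligned triangles $T'_1,T'_2$ of pairwise touching polygons, on opposite sides of a common row edge. Their polygons have the form
$$\Pi,\qquad\Pi+\mathbf v,\qquad-\Pi+\mathbf z_1,\qquad-\Pi+\mathbf z_2.$$
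The contacts say that $|\mathbf v|$ is the length of the longest chord of $\Pi$ in that direction, and that the four points $\mathbf z_k/2$ and $(\mathbf z_k-\mathbf v)/2$ lie on $\partial\Pi$. These points form a half-length parallelogram of area $\frac12(|T'_1|+|T'_2|)$. The $W$-terms vanish on edges with $m=0$ and cancel on the row edge. Thus
$$\hat A(T'_1)+\hat A(T'_2)\ge2\Delta.\tag{22}$$
Choose the row edge as in Lemma 8(1). Then both models are minimizers, so (19) and (22) give
$$\Delta\le A_*+O(\alpha^3).\tag{23}$$

Fix small neighbourhoods of the finitely many minimizers. Call a Delaunay triangle *critical* if its sides are at most $2+B\alpha^2$ and its model lies in one of these neighbourhoods. By compactness, (19) and (23), there is an $\eta'>0$ such that for large $n$,
$$\hat A(T)\ge\begin{cases}\Delta-O(\alpha^3)&\text{if $T$ is critical,}\\ \Delta+\eta'\alpha^2&\text{otherwise.}\end{cases}$$

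A critical triangle has exactly one edge with $m>\frac12$. Consider its neighbour across that edge.

If the neighbour is critical, pair the two triangles. Keep one polygon of the common edge fixed relative to the direction of that edge, and rotate the other three polygons to obtain two nearby aligned models. Their touching realizations share a row edge. By (21) and (22), the original pair has total $\hat A$ at least $2\Delta$.

If the neighbour is not critical, charge the deficit $O(\alpha^3)$ to it. It receives at most three such charges. For large $n$, its surplus $\eta'\alpha^2$ covers them.

The mean of $\hat A$ is therefore at least $\Delta$, and
$$\delta(\Pi_n)\le\frac{|\Pi_n|}{2\Delta}=\delta^*(\Pi_n).$$
This proves Theorem 2. ∎
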